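\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\norm}[1]{\left\|#1\right\|}


\begin{document}

\title[GWP and scattering for septic NLS on $\R$]{Global well-posedness and scattering for the one-dimensional, defocusing, septic nonlinear Schr\"odinger equation at every subcritical regularity}
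\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing septic nonlinear Schr\"odinger equation on the line is globally well-posed and scatters in $H^s(\R)$ for every $s>1/6$, which is the whole subcritical range. Global existence was previously known for $s>39/89$. The result holds for all nonlinearities $|u|^{2k}u$ with integer $k\ge3$ and all $s>1/2-1/k$. At the critical regularity itself, we obtain global existence and scattering for large data whose frequency envelope is at most $\exp(-C\sqrt{\log N})$ along some sequence of frequencies $N\to\infty$. The proof rests on normal form corrections to the frequency-localized conservation laws, which yield almost Morawetz estimates that depend neither on the mass nor on the length of the time interval.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

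We consider the Cauchy problem for the defocusing nonlinear Schr\"odinger equation (NLS) on the line,
\begin{equation}\label{NLS}
\begin{cases}
i\partial_t u+\Delta u=|u|^{2k}u,\\
u(0,x)=u_0(x)\in H^s(\R),
\end{cases}
\end{equation}
where $k\ge3$ is an integer. The septic equation is the case $k=3$. If $u$ is a solution, then so is
\begin{equation}\label{scaling}
u^{[N]}(t,x):=N^{-1/k}u(t/N^2,x/N),\qquad N>0,
\end{equation}
and this rescaling preserves the $\dot H^{s_c}$ norm, where
\[
s_c:=\frac12-\frac1k\qquad(s_c=1/6\text{ for the septic equation}).
\]
The problem is locally well-posed for $s\ge s_c$ \cite{CW90,Caz03} and ill-posed for $0<s<s_c$ \cite{CCT03}. Smooth solutions conserve
\[
\text{Mass}:=\int_\R|u|^2\,dx,\qquad
\text{Energy}:=E(u)=\int_\R\frac12|\partial_xu|^2+\frac1{2k+2}|u|^{2k+2}\,dx.
\]
Solutions with $H^1$ data are therefore global, and they scatter \cite{Nak99}. Global existence and scattering are conjectured for all data in $\dot H^{s_c}(\R)$; see \cite{CHVZ08,LY}.

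The study of global solutions with infinite energy goes back to Bourgain's Fourier truncation method \cite{Bou98} and to the $I$-method of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT02,CKSTT08}. For \eqref{NLS}, the best results we know of are due to Colliander--Holmer--Visan--Zhang and to Lee--Yu.

\begin{proposition}[\cite{CHVZ08,LY}]
The problem \eqref{NLS} is globally well-posed and scatters in $H^s(\R)$ for $s>\frac{8k-16}{9k-14}$, which for $k=3$ reads $s>8/13$. For $k=3$ and $39/89<s<1$, it is globally well-posed in $H^s(\R)$, and the $H^s$ norm grows at most polynomially in time.
\end{proposition}

Lee and Yu also remark that their method gives scattering for the septic equation when $s>6/11$. In higher dimensions, the whole subcritical range has been reached by Dodson \cite{Dod19} for radial data, and recently for general data by Su and Zhao \cite{SZ} (the cubic equation on $\R^3$) and by Wang \cite{Wang} (odd powers on $\R^2$). These results do not include the critical exponent. See \cite{MMSZ} for general powers in dimensions $d\ge3$. Our main result settles the subcritical range in one dimension.

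\begin{theorem}[Main Theorem]\label{main}
Let $k\ge3$ be an integer and $s>s_c$; in the septic case, let $s>1/6$. Then \eqref{NLS} is globally well-posed in $H^s(\R)$, and
\[
\norm{u}_{L^{3k}_{t,x}(\R\times\R)}\le(2+\norm{u_0}_{H^s})^{C(k,s)},\qquad
\sup_{t\in\R}\norm{u(t)}_{H^s}\le C(k,s,\norm{u_0}_{H^s}).
\]
Moreover, there are $u_\pm\in H^s(\R)$ such that $\norm{u(t)-e^{it\Delta}u_\pm}_{H^s}\to0$ as $t\to\pm\infty$.
\end{theorem}

The proof is scale-invariant, and it also applies to large data at the critical regularity. With $\delta:=\frac1{100k}$ and $P_L$ the Littlewood--Paley projections, define the critical frequency envelope
\begin{equation}\label{envelope}
c_N(u_0):=\sup_{L\in2^\Z}\min\Big(\frac LN,\frac NL\Big)^{\delta}L^{s_c}\norm{P_Lu_0}_{L^2},\qquad N\in2^\Z.
\end{equation}
It satisfies $\sum_Nc_N(u_0)^2\sim\norm{u_0}_{\dot H^{s_c}}^2$.

\begin{theorem}[Critical data]\label{critical}
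For each integer $k\ge3$ there is a constant $C_*$ with the following property. If $u_0\in\dot H^{s_c}(\R)$ and
\begin{equation}\label{gap}
\liminf_{N\to\infty}\,e^{C_*\sqrt{\log N}}c_N(u_0)<\infty,
\end{equation}
then the solution with data $u_0$ is global. If in addition $u_0\in L^2(\R)$, then $u\in L^{3k}_{t,x}(\R\times\R)$ and $u$ scatters in $H^{s_c}(\R)$ in both time directions.
\end{theorem}

\begin{remark}
Condition \eqref{gap} holds if $\langle\xi\rangle^{s_c}e^{C_*\sqrt{\log\langle\xi\rangle}}\widehat{u_0}\in L^2$, which is weaker than $u_0\in H^s$ for any $s>s_c$. It also holds, with no regularity beyond $\dot H^{s_c}$, if $\widehat{u_0}$ vanishes on the sets $\{|\log(|\xi|/N_j)|\le\delta^{-1}C_*\sqrt{\log N_j}\}$ for some dyadic $N_j\to\infty$, however sparse. In particular, every element of $H^{s_c}$ is a sum of two data that satisfy \eqref{gap}.
\end{remark}

\begin{remark}
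By \cite{CCT03}, the threshold in Theorem \ref{main} cannot be lowered. We do not prove the conjecture for arbitrary data in $\dot H^{s_c}$, or in $H^{s_c}$. Our iteration gains a factor $\exp(-\kappa\log^2(1/c_N))$, with $\kappa=\kappa(k)>0$, and this has to beat a power of $N$. Square summability of $c_N$ is not enough for that.
\end{remark}

Several ideas in the proof come from earlier work. Su and Zhao \cite{SZ} introduced an interaction functional that pairs a high-frequency density with the low-frequency \emph{energy} density, together with an induction on frequency that ends with a crude polynomial bound. That induction is in the spirit of Dodson's long-time Strichartz estimates \cite{Dod19}. The pairing of energy with momentum that we use appears in Wang \cite{Wang}. The bilinear identity \eqref{PV} is due to Planchon and Vega \cite{PV09}; see also \cite{CGT09}. Correcting densities and fluxes by a division of symbols before inserting them in a Morawetz functional is the method of Ifrim and Tataru \cite{IT23} for small solutions of cubic equations. The following points are specific to our problem.
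\begin{enumerate}
\item In \cite{SZ,Wang}, the nonlinear errors are bounded by the size of products such as $|u_{\mathrm{low}}|^{2k}|u_{\mathrm{high}}|^2$. On the line, the energy does not control the space-time integral of this product. A low-frequency profile of small height $\lambda$ and length $\lambda^{-2k-2}$ has energy of order one, whereas $\int|u_{\mathrm{low}}|^{2k}dx\sim\lambda^{-2}$, so a wave that crosses it undergoes a large phase shift. We must therefore use cancellation. Proposition \ref{normalform} shows that, up to total derivatives in $t$ and $x$, every source term in the localized conservation laws either has higher degree or contains a null form.
\item We use no Strichartz estimates on long intervals. At a single frequency we control only $\partial_x|P_Nu|^2$ in $L^2_{t,x}$, and hence $P_Nu$ in $L^8_{t,x}$. This suffices because $2k+2\ge8$.
\item The resulting recursion (Proposition \ref{recursion}) contains no loss in the mass or in time, not even a logarithmic one. This is what gives Theorem \ref{critical}. The mass enters only through a crude Morawetz bound at the last step of the recursion.
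\end{enumerate}

Section \ref{sec:prelim} fixes notation and collects the bilinear identities, and Section \ref{sec:lwp} recalls the local theory. Section \ref{sec:energy} constructs the corrected conservation laws and bounds the energy increment. The almost Morawetz estimates are proved in Section \ref{sec:morawetz}, and the two theorems in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Throughout, we set
\[
F(u)=|u|^{2k}u,\qquad q=2k+2,\qquad\gamma=\frac2{k+2},\qquad\beta=\frac{s_c}4,\qquad\delta=\frac1{100k}.
\]
Three more constants, depending only on $k$, will be fixed in this order: a large dyadic number $K$ (Lemma \ref{coercive}), a larger dyadic number $\Lambda$ (Lemma \ref{densityflux}), and a small $\e_*>0$. Implicit constants may depend on $k$, and on $K$ and $\Lambda$ once these are fixed, but never on $\e_*$. For a time interval $J$ we abbreviate $\norm{f}_r=\norm{f}_{L^r_{t,x}(J\times\R)}$.

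Let $0\le\varphi\le1$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $N\in2^\Z$, let $P_{\le N}$ be the multiplier with symbol $\varphi(\xi/N)$, and put $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$. We write $u_{\le N}$, $u_N$, $u_{>N}$ for the projections of $u$, and $u_{L<\cdot\le N}=u_{\le N}-u_{\le L}$. The letters $L,N,\nu$ always denote dyadic numbers.

We will use two elementary inequalities:
\begin{align}
\norm{f}_{L^\infty_x}^{k+2}&\lesssim\int|f|^{k+1}|f_x|\,dx\lesssim E(f),\label{Linfty}\\
\norm{f}_8^8&\lesssim\norm{f}_{L^\infty_tL^2_x}^4\norm{\partial_x|f|^2}_2^2.\label{L8}
\end{align}
The second follows from $\norm{f}_{L^\infty_x}^3\lesssim\norm{f}_{L^2_x}\norm{\partial_x|f|^2}_{L^2_x}$.

Fourier multipliers produce translations, which we track as follows. Let $\tau_yf(t,x)=f(t,x+y)$. For a product of $n$ factors, define
\[
\norm{g_1\cdots g_n}_r^*:=\sup_{y\in\R^n}\norm{\tau_{y_1}g_1\cdots\tau_{y_n}g_n}_r.
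\]
We write $f=O^*(g_1\cdots g_n)$ if
\[
|f|\le\int_{\R^n}|\tau_{y_1}g_1\cdots\tau_{y_n}g_n|\,d\mu(y)
\]
for a time-independent positive measure $\mu$ of mass $O(1)$. In that case $\norm{f}_r\lesssim\norm{g_1\cdots g_n}_r^*$ by Minkowski's inequality. An integer power $g^j$ counts as $j$ factors. By the arithmetic--geometric mean inequality, all copies of one function may be given the same translation. If a multiplier has a kernel with $L^1$ norm $O(1)$, then it maps $g$ to $O^*(g)$. We also need the null forms
\[
Q_-(f,g)=\partial_x(f\bar g),\qquad Q_+(f,g)=f_xg-fg_x,
\]
which are related by the pointwise identity
\begin{equation}\label{Qpm}
|Q_+(f,g)|^2=|Q_-(f,g)|^2-\partial_x|f|^2\,\partial_x|g|^2.
\end{equation}
When $Q_\pm(f,g)$ is a factor in a starred expression, $f$ and $g$ are translated independently.

\subsection{Bilinear Estimates}
The functions in this subsection are smooth in time with values in $H^\infty(\R)$, and $J$ is compact. Define
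\begin{gather*}
\rho(f)=|f|^2,\qquad p(f)=2\im(\bar ff_x),\qquad\cT(f)=4|f_x|^2-\partial_x^2|f|^2,\\
e(f)=\tfrac12|f_x|^2+\tfrac1q|f|^q,\qquad\phi(f)=\im\big(\bar f_x(f_{xx}-F(f))\big).
\end{gather*}
If $if_t+f_{xx}=G$, then direct calculation gives
\begin{equation}\label{massmom}
\partial_t\rho(f)+\partial_xp(f)=2\im(\bar fG),\qquad
\partial_tp(f)+\partial_x\cT(f)=2\re(\bar f_xG-\bar fG_x).
\end{equation}
If $iw_t+w_{xx}=F(w)+G$, then
\begin{equation}\label{energylaw}
\partial_te(w)+\partial_x\phi(w)=\im(\bar w_xG_x)+\im\big(\overline{F(w)}G\big).
\end{equation}
An integration by parts gives the identity of \cite{PV09},
\begin{equation}\label{PV}
\int_\R\rho(f)\cT(g)+\rho(g)\cT(f)-2p(f)p(g)\,dx=4\int_\R|Q_-(f,g)|^2\,dx.
\end{equation}

\begin{lemma}\label{interaction}
Suppose that $\partial_tX_j+\partial_x\Phi_j=R_j$ for $j=1,2$, where $X_j\in C^1(J;L^1)$ and $\Phi_j\in C(J;W^{1,1})$. With $m_j=\norm{X_j}_{L^\infty_tL^1_x}$, we have
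\[
\Big|\int_J\int_\R X_1\Phi_2-X_2\Phi_1\,dx\,dt\Big|\le2m_1m_2+m_1\norm{R_2}_1+m_2\norm{R_1}_1.
\]
\end{lemma}

\begin{proof}
The time derivative of $\iint_{x'<x}X_1(x')X_2(x)\,dx'dx$ equals
\[
\int_\R X_1\Phi_2-X_2\Phi_1\,dx+\iint_{x'<x}R_1(x')X_2(x)+X_1(x')R_2(x)\,dx'dx.
\]
Integrate over $J$.
\end{proof}

The next lemma expresses that high-frequency waves move faster than low-frequency energy.

\begin{lemma}\label{coercive}
There is a dyadic $K\ge16k$, depending only on $k$, such that the following holds for all $L\ge K$. If $\widehat w$ is supported in $|\xi|\le2$, $\norm{w}_\infty\le1$, and $\widehat g$ is supported in $L/2\le|\xi|\le2L$, then
\[
L^2\norm{e(w)g^2}_1^*\lesssim\sup_{y\in\R}\Big|\int_J\int_\R e(w)\,\tau_y\cT(g)-\phi(w)\,\tau_yp(g)\,dx\,dt\Big|.
\]
\end{lemma}

\begin{proof}
Let $W=\norm{e(w)g^2}_1^*$. Since $g=L^{-1}O^*(g_x)$, we have $L^2W\lesssim\sup_y\iint e(w)|\tau_yg_x|^2$. The function $e(w)$ has frequencies at most $2q$, so $\partial_x^2e(w)=O^*(e(w))$. Integrating by parts, $|\iint e(w)\,\tau_y\partial_x^2|g|^2|\lesssim W$. Next, $w_{xx}=O^*(w_x)$ and $|F(w)|\le|w|^{k+1}$, so $\phi(w)=O^*(e(w))$. Since $p(g)=L\,O^*(g^2)$, it follows that $|\iint\phi(w)\,\tau_yp(g)|\lesssim LW$. The terms $O(W)$ and $O(LW)$ can be absorbed when $K$ is large.
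\end{proof}

\section{Local Well-Posedness}\label{sec:lwp}

We recall the standard critical theory; see \cite{CW90,Caz03,Tao06}. It is used only to pass from bounds on smooth solutions to the statements of the theorems.

\begin{lemma}\label{lwp}
For $u_0\in\dot H^{s_c}(\R)$ there is a unique maximal solution $u\in C(I;\dot H^{s_c})$ such that $u\in L^{3k}_{t,x}$ and $|\nabla|^{s_c}u\in L^6_{t,x}$ on compact subintervals of $I$. Moreover:
\begin{enumerate}
\item If $u_0^n\to u_0$ in $\dot H^{s_c}$ and $J\subset I$ is compact, then the corresponding solutions exist on $J$ for large $n$ and converge to $u$ in $L^{3k}_{t,x}(J\times\R)$.
\item If an endpoint of $I$ is finite, then the $L^{3k}_{t,x}$ norm of $u$ is infinite near that endpoint.
\item If $u_0\in H^s$ with $s\ge s_c$, then $u\in C(I;H^s)$, and $u$ depends continuously on $u_0$ in this space on compact subintervals. If also $\norm{u}_{L^{3k}_{t,x}(I\times\R)}\le B$, then $I=\R$, $\sup_t\norm{u(t)}_{H^s}\le C(s,B)\norm{u_0}_{H^s}$, and $u$ scatters in $H^s$ in both directions.
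\item If $u_0\in H^\infty$, then $u\in C^\infty(\R;H^\infty)$, and mass and energy are conserved.
\end{enumerate}
\end{lemma}

These facts follow in the usual way from the Strichartz estimates, the Sobolev embedding $\norm{u}_{3k}\lesssim\norm{|\nabla|^{s_c}u}_{L^{3k}_tL^r_x}$ for the admissible pair $(3k,r)$, and the fractional Leibniz bound
\[
\norm{|\nabla|^\sigma F(u)}_{6/5}\lesssim_\sigma\norm{u}_{3k}^{2k}\norm{|\nabla|^\sigma u}_6,\qquad\sigma\ge0,
\]
together with its analogue for differences.

\section{Energy Increment}\label{sec:energy}

In this section and the next, $u$ is an $H^\infty$ solution of \eqref{NLS} and $J$ is a compact interval. We measure $u$ by the scale-invariant truncated energies
\[
\cE_N(t):=N^{-1-2/k}E(u_{\le N}(t)),\qquad
\e_N:=\sup_{L\ge1}\ \sup_{t\in J}\ L^{-\delta}\cE_{LN}(t)^{1/2}.
\]
The rescaling \eqref{scaling} maps frequency $N$ to frequency $1$, and the quantities $\cE_N,\e_N$ for $u$ on $J$ are the quantities $\cE_1,\e_1$ for $u^{[N]}$ on $N^2J$. Since $E(u_{\le N/L})\lesssim E(u_{\le N})$, we have
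\begin{equation}\label{slow}
\e_{LN}\le L^\delta\e_N,\qquad\e_{N/L}\lesssim L\e_N\qquad(L\ge1).
\end{equation}
We say that \emph{$u$ is small above $N$} if $\e_L\le\e_*$ for all $L\ge N$. No condition is placed on the mass or on $|J|$.

By scaling, it is enough to prove our estimates at $N=1$. There we write
\[
\e=\e_1,\qquad v=u_{\le\Lambda},\qquad h=u_{1/\Lambda<\cdot\le\Lambda},\qquad
G_\nu=P_{\le\nu}\big(F(u)-F(u_{\le K\nu})\big).
\]
By \eqref{Linfty} and the frequency supports,
\begin{equation}\label{basic}
\norm{v}_\infty\lesssim\e^\gamma,\qquad\norm{h}_{L^\infty_tL^2_x}\lesssim\e,\qquad
h=O^*(v_x),\qquad v_x=O^*(v).
\end{equation}
We take $\e_*$ small enough that $\norm{u_{\le1}}_\infty\le1$ when $u$ is small above $1$. All error terms will be measured by
\begin{equation}\label{defD}
D_1:=\sum_\pm\norm{Q_\pm(v_x,h)\,h\,v^{2k-1}}_1^*+\norm{v_xh^2v^{2k+1}}_1^*+\norm{h^2v^{2k+3}}_1^*
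+\sum_{1\le\nu\le\Lambda}\norm{e(u_{\le\nu})^{1/2}G_\nu}_1^*.
\end{equation}
We let $D_N$ denote the quantity $D_1$ for $u^{[N]}$ on $N^2J$.

\begin{theorem}\label{increment}
If $u$ is small above $N$, then
\[
\sup_{t_1,t_2\in J}|\cE_N(t_2)-\cE_N(t_1)|\lesssim\e_N^{2+\gamma}+D_N.
\]
\end{theorem}

The proof depends on a multilinear decomposition, which we establish first. Normalize the Fourier transform by $u=\int e^{ix\xi}\widehat u\,d\xi$. For even $n$ and $m\in C_c^\infty(\R^n)$, set
\begin{gather*}
\cM[m](t,x)=\int_{\R^n}e^{ix\Xi}m(\xi)\,\widehat u(t,\xi_1)\overline{\widehat u(t,\xi_2)}\cdots\widehat u(t,\xi_{n-1})\overline{\widehat u(t,\xi_n)}\,d\xi,\\
\Xi=\xi_1-\xi_2+\dots-\xi_n,\qquad\Omega=\xi_1^2-\xi_2^2+\dots-\xi_n^2.
\end{gather*}
Then
\begin{equation}\label{derivs}
\partial_x\cM[m]=i\cM[\Xi m],\qquad
\partial_t\cM[m]=-i\cM[\Omega m]+i\sum_{j=1}^n(-1)^j\cM_j[m],
\end{equation}
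where $\cM_j[m]$ has $F(u)$ in place of the $j$th copy of $u$.

Writing $m$ as a Fourier integral expresses $\cM[m]$ as an integral of products of translates of $u$ and $\bar u$ against a Schwartz kernel. If $\Lambda$ is large depending on $m$, each copy of $u$ may first be replaced by $v$. It may be replaced by $h$ if its frequency variable does not vanish on $\supp m$. With a partition of unity, we conclude that for large $\Lambda$,
\begin{equation}\label{count}
\cM[m]=O^*(h^rv^{n-r})\quad\text{if every point of $\supp m$ has at least $r$ nonzero coordinates.}
\end{equation}

\begin{proposition}\label{normalform}
Let $m\in C_c^\infty(\R^q\setminus\{0\})$ be real-valued, let $\Lambda$ be sufficiently large depending on $m$, and let $u$ be small above $1$. Then
\[
\im\cM[m]=\partial_tA+\partial_xB+R,
\]
where $A,B,R$ are real and
\[
A=O^*(h^2v^{2k}),\qquad B=O^*(hv^{2k+1}),\qquad\norm{R}_1\lesssim D_1.
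\]
If every point of $\supp m$ has at least two nonzero coordinates, then $B=O^*(h^2v^{2k})$. The implicit constants depend on $m$.
\end{proposition}

\begin{proof}
\textbf{Step 1}: \emph{Symmetrization.} The form $\cM[m]$ is unchanged if we average $m$ over permutations of the odd variables and over permutations of the even variables. Let $m_0$ be this average, and let $\sigma$ exchange $\xi_{2j-1}$ and $\xi_{2j}$ for every $j$. Since $m$ is real, $\overline{\cM[m_0]}=\cM[m_0\circ\sigma]$. Hence
\[
\im\cM[m]=\frac1{2i}\cM[\widetilde m],\qquad\widetilde m=m_0-m_0\circ\sigma.
\]
The symbol $\widetilde m$ inherits the support assumptions on $m$. It vanishes whenever the list of odd variables is a permutation of the list of even variables.

\textbf{Step 2}: \emph{Division.} Fix $\xi^0\in\supp\widetilde m$ and let $\cH=\{j:\xi_j^0\ne0\}$, which is not empty. We claim that near $\xi^0$,
\begin{equation}\label{division}
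\widetilde m=\Xi b+\Omega a+\sum_{i,j,l}\xi_i(\xi_i-\xi_j)r_{ijl}
\end{equation}
with smooth coefficients. Here the sum runs over distinct indices $i,j,l$ with $j,l\in\cH$, and $a=0$ if $|\cH|=1$.

\emph{Case I}: $\Xi(\xi^0)\ne0$. Divide by $\Xi$. This case includes $|\cH|=1$.

\emph{Case II}: $\Xi(\xi^0)=0$ and $\Omega(\xi^0)\ne0$. Divide by $\Omega$.

\emph{Case III}: $\Xi(\xi^0)=\Omega(\xi^0)=0$, and $\xi_i^0\ne\xi_j^0$ for some $i,j\in\cH$. If $\cH$ were $\{i,j\}$, then $\Omega(\xi^0)=0$ would force $i$ and $j$ to have opposite parity, and $\Xi(\xi^0)=0$ would give $\xi_i^0=\xi_j^0$. So there is a third index $l\in\cH$, and we divide by $\xi_i(\xi_i-\xi_j)$.

\emph{Case IV}: $\Xi(\xi^0)=0$, and all nonzero coordinates of $\xi^0$ are equal. Then $\cH$ contains as many odd as even indices. Fix $j\in\cH$. By Step 1, $\widetilde m$ vanishes on the line
\[
\{\xi_i=0\text{ for }i\notin\cH,\quad\xi_i=\xi_j\text{ for }i\in\cH\}.
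\]
By Taylor's formula, $\widetilde m$ is a combination, with smooth coefficients, of the functions $\xi_i$ ($i\notin\cH$) and $\xi_i-\xi_j$ ($i\in\cH\setminus\{j\}$). For $i\notin\cH$, the function $\xi_i$ is a smooth multiple of $\xi_i(\xi_i-\xi_j)$ near $\xi^0$, and we can choose $l\in\cH\setminus\{j\}$. For $i\in\cH\setminus\{j\}$ and $|\cH|\ge4$, the function $\xi_i-\xi_j$ is also a smooth multiple of $\xi_i(\xi_i-\xi_j)$, and we can choose $l\in\cH\setminus\{i,j\}$. Finally, if $\cH=\{i,j\}$, then $\xi_i-\xi_j$ equals $\pm\Xi$ plus a linear combination of the variables with index outside $\cH$, which we have already treated. This proves the claim.

By a finite partition of unity, $\widetilde m$ is a sum of symbols of the form \eqref{division} whose coefficients are compactly supported in $\{\xi_j\ne0\text{ for all }j\in\cH\}$. We treat one such symbol.

\textbf{Step 3}: \emph{Estimates.} By \eqref{derivs} and \eqref{count}, the term $\Xi b$ contributes $\partial_xB$, with $B$ as stated. The factor $\xi_i(\xi_i-\xi_j)$ differentiates the $i$th input and then combines it with the $j$th input through $Q_-$ if $i,j$ have opposite parity, and through $Q_+$ otherwise, up to a constant and a complex conjugation. Since $j,l\in\cH$,
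\[
\cM[\xi_i(\xi_i-\xi_j)r_{ijl}]=O^*\big(Q_\pm(v_x,h)\,h\,v^{2k-1}\big),
\]
and we put this term in $R$.

By \eqref{derivs} and \eqref{count} again, the term $\Omega a$ contributes $\partial_tA$, with $A=O^*(h^2v^{2k})$, plus constant multiples of the terms $\cM_j[a]$. Choose $\nu\ge1$ with $\supp a\subset[-\nu,\nu]^q$, and take $\Lambda\ge\nu$. In $\cM_j[a]$ we may replace $F(u)$ by
\[
P_{\le\nu}F(u)=P_{\le\nu}F(u_{\le K\nu})+G_\nu.
\]
The first summand gives a form $\cM[a']$ of degree $4k+2$. Every point of $\supp a'$ has two nonzero coordinates, because a nonzero alternating sum of frequencies has a nonzero term. Thus $\cM[a']=O^*(h^2v^{4k})$, and its $L^1$ norm is $O(D_1)$ since $4k\ge2k+3$ and $\norm{v}_\infty\lesssim1$. For the second summand, choose $i\in\cH\setminus\{j\}$ and write $a=\xi_i\cdot(a/\xi_i)$. The contribution is $O^*(\partial_xu_{\le\nu}\,G_\nu\,v^{2k})$, whose $L^1$ norm is also $O(D_1)$. Taking real parts completes the proof.
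\end{proof}

We now apply the proposition to the three conservation laws.

\begin{lemma}\label{densityflux}
There is a dyadic $\Lambda\ge2K$, depending only on $k$, such that the following holds. If $u$ is small above $1$ and $w=u_{\le1}$, then
\begin{align}
\partial_t\big(\rho(u_1)+A^\rho\big)+\partial_x\big(p(u_1)+B^\rho\big)&=R^\rho,\label{df-mass}\\
\partial_t\big(p(u_1)+A^p\big)+\partial_x\big(\cT(u_1)+B^p\big)&=R^p,\label{df-mom}\\
\partial_t\big(e(w)+A^e\big)+\partial_x\big(\phi(w)+B^e\big)&=R^e,\label{df-en}
\end{align}
where
\[
A^\rho,A^p,A^e,B^\rho,B^p=O^*(h^2v^{2k}),\qquad B^e=O^*(hv^{2k+1}),\qquad
\norm{R^\rho}_1+\norm{R^p}_1+\norm{R^e}_1\lesssim D_1.
\]
\end{lemma}

\begin{proof}
Let $\zeta=\xi_1-\xi_2+\dots+\xi_{q-1}$, and let $\psi$ be the symbol of $P_1$. We use \eqref{massmom} with $f=u_1$ and
\[
G=P_1F(u)=P_1F(u_{\le2K})+P_1G_2.
\]
The contributions of $P_1G_2$ are $O^*(\partial_xu_{\le2}\,G_2)$, so they belong to the remainders. The other contributions are $\im\cM[m]$ and $\im\cM[(\xi_q+\zeta)m]$, where
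\[
m=2\psi(\xi_q)\psi(\zeta)\prod_{j<q}\varphi(\xi_j/2K).
\]
On $\supp m$ we have $\xi_q\ne0$ and $\zeta\ne0$, so at least two coordinates are nonzero. Proposition \ref{normalform} gives \eqref{df-mass} and \eqref{df-mom}.

For the energy we use \eqref{energylaw} with
\[
G=G'+G_1,\qquad G'=P_{\le1}F(u_{\le K})-F(w).
\]
The contributions of $G_1$ are $O^*(e(w)^{1/2}G_1)$. The multilinear expression $G'$ has the real symbol
\[
m'=\varphi(\zeta)\prod_{j<q}\varphi(\xi_j/K)-\prod_{j<q}\varphi(\xi_j),
\]
which is compactly supported in $\R^{q-1}$ and vanishes near the origin. Hence Proposition \ref{normalform} applies to $\im(\bar w_xG'_x)=\im\cM[\xi_q\varphi(\xi_q)\zeta m']$.

Finally, $\overline{F(w)}G'=\cM[m'']$ for some $m''\in C_c^\infty(\R^{4k+2}\setminus\{0\})$. At each point of $\supp m''$, either $\Xi\ne0$ or two coordinates are nonzero. A partition of unity, \eqref{derivs} and \eqref{count} give
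\[
\overline{F(w)}G'=\partial_xO^*(hv^{4k+1})+O^*(h^2v^{4k}).
\]
Since $\norm{v}_\infty\lesssim1$, these terms have the required form. Only finitely many symbols have appeared, and they depend only on $k$ and $K$. We fix $\Lambda$ large enough for all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{increment}]
Rescale to $N=1$ and integrate \eqref{df-en} over $[t_1,t_2]\times\R$. By \eqref{basic},
\[
\norm{A^e}_{L^\infty_tL^1_x}\lesssim\norm{h}_{L^\infty_tL^2_x}^2\norm{v}_\infty^{2k}\lesssim\e^{2+\gamma},
\]
and $\norm{R^e}_1\lesssim D_1$.
\end{proof}

\section{Almost Morawetz Estimates}\label{sec:morawetz}

The space-time quantity that we control is
\[
Y_1:=\sum_{1\le L\le K}\big(\norm{Q_-(u_1,u_L)}_2^*\big)^2+\sup_{L\ge K}L^{1+s_c}\norm{e(u_{\le1})u_L^2}_1^*.
\]
Let $Y_N$ be the quantity $Y_1$ for $u^{[N]}$ on $N^2J$, and set
\[
Z_N:=\sup_{L\ge1}L^{-\beta}Y_{LN},\qquad S:=\norm{u}_q^q.
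\]
These are finite because $u$ is smooth and $J$ is compact. Note that $Z_{LN}\le L^\beta Z_N$ for $L\ge1$, and that $S$ becomes $N^{2s_c}S$ when $u$ is replaced by $u^{[N]}$.

\begin{proposition}\label{morawetz}
If $u$ is small above $1$, then
\[
Y_1\lesssim\e_1^2+\sup_{L\ge1}L^{-s_c}D_L+\e_*^\gamma Y_\Lambda.
\]
\end{proposition}

\begin{proof}
Fix $L\ge1$ and put $\tilde v=u_{\le\Lambda L}$, $\tilde h=u_{L/\Lambda<\cdot\le\Lambda L}$. Applying Lemma \ref{densityflux} to $u^{[L]}$ and scaling back gives mass and momentum identities for $u_L$. The momentum identity is
\begin{equation}\label{momL}
\partial_t\big(p(u_L)+\tilde A\big)+\partial_x\big(\cT(u_L)+\tilde B\big)=\tilde R,
\end{equation}
where, uniformly in $L$,
\begin{equation}\label{momLbounds}
\begin{gathered}
L\tilde A,\ \tilde B=O^*(\tilde h^2\tilde v^{2k}),\qquad\norm{\tilde v}_\infty\lesssim L^{1/k}\e_*^\gamma,\\
\norm{p(u_L)+\tilde A}_{L^\infty_tL^1_x}\lesssim L^{1-2s_c},\qquad\norm{\tilde R}_1\lesssim L^{1-2s_c}D_L.
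\end{gathered}
\end{equation}
The three corrected densities in Lemma \ref{densityflux} have $L^\infty_tL^1_x$ norm $O(\e^2)$.

We apply Lemma \ref{interaction} to one identity at frequency $1$ and one at frequency $L$, the latter translated by an arbitrary $y$. We call the terms $A,B$ \emph{corrections}. Let $\mathcal C_L$ be the supremum over $y$ of the $L^1_{t,x}$ norms of those products in $X_1\Phi_2-X_2\Phi_1$ that contain at least one correction.

For $L\le K$, we pair the mass of $u_1$ with the momentum of $u_L$, and the mass of $u_L$ with the momentum of $u_1$. Adding the results and using \eqref{PV}, we get
\begin{equation}\label{diag}
\big(\norm{Q_-(u_1,u_L)}_2^*\big)^2\lesssim\e^2+D_1+D_L+\mathcal C_L.
\end{equation}
For $L\ge K$, we pair \eqref{df-en} with \eqref{momL}. By Lemma \ref{coercive} and \eqref{momLbounds},
\begin{equation}\label{offdiag}
L^2\norm{e(u_{\le1})u_L^2}_1^*\lesssim L^{1-2s_c}(\e^2+D_1+D_L)+\mathcal C_L.
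\end{equation}

It remains to estimate $\mathcal C_L$. By \eqref{basic}, every density, flux and correction at frequency $1$ is $O^*(e(v))$. The corrections at frequency $1$ are in fact $O^*(v_xv^{2k+1})$, and hence $\e_*^\gamma O^*(e(v))$.

\textbf{Case I}: $L\le K\Lambda^2$. Here powers of $L$ are harmless. The densities, fluxes and corrections at frequency $L$ are $O^*(\tilde h^2)$, and the corrections are $O^*(\tilde h^2\tilde v^{2k})$. Also
\[
e(v)=O^*(v_xv)+O^*(v^3),\qquad v=O^*(\tilde v),\qquad v_x=O^*(\tilde v_x).
\]
Thus every product that contains a correction is
\[
O^*(\tilde v_x\tilde h^2\tilde v^{2k+1})+O^*(\tilde h^2\tilde v^{2k+3}),
\]
and $\mathcal C_L\lesssim D_L$.

\textbf{Case II}: $L>K\Lambda^2$. Only \eqref{offdiag} is relevant. The terms $p(u_L)$ and $\cT(u_L)$ are $L^2O^*(\tilde h^2)$. By \eqref{momLbounds}, the terms $\tilde A$ and $\tilde B$ are $\e_*^\gamma L^2O^*(\tilde h^2)$. The function $\tilde h$ is a sum of $O(1)$ pieces $u_{L'}$ with $L'\sim L$ and $L'\ge K\Lambda$. By the definition of $Y_\Lambda$,
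\[
\mathcal C_L\lesssim\e_*^\gamma L^2\norm{e(v)\tilde h^2}_1^*\lesssim\e_*^\gamma L^{1-s_c}Y_\Lambda.
\]
Multiply \eqref{offdiag} by $L^{s_c-1}$, take the supremum over $L\ge K$, and add the estimates \eqref{diag}.
\end{proof}

From now on, let $\Lambda_1=2K\Lambda$.

\begin{lemma}[Estimate for the error terms]\label{error}
If $u$ is small above $N$, then
\[
D_N\lesssim\e_N^\gamma Z_{N/\Lambda_1}\qquad\text{and}\qquad D_N\lesssim N^{2s_c}S.
\]
\end{lemma}

\begin{proof}
Rescale to $N=1$. The second bound follows from H\"older's inequality. Indeed, the first three expressions in \eqref{defD} are controlled by products of at least $q$ bounded factors, each with $L^q$ norm $O(\norm{u}_q)$. For the fourth, $\norm{e(u_{\le\nu})^{1/2}}_q\lesssim\norm{u}_q$ and $\norm{G_\nu}_{q'}\lesssim\norm{u}_q^{q-1}$.

For the first bound, write $Z=Z_{1/\Lambda_1}$ and split
\[
v=\ell+g,\qquad\ell=u_{\le1/\Lambda_1},\qquad g=\sum_{1/\Lambda_1<L\le\Lambda}u_L.
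\]
Every dyadic piece of $h$ has frequency at least $K/\Lambda_1$, so the definition of $Y_{1/\Lambda_1}$ gives
\begin{equation}\label{lowhigh}
\norm{\ell_xh}_2^*+\norm{\ell^{k+1}h}_2^*\lesssim Z^{1/2}.
\end{equation}
For $1/\Lambda_1<L\le L'\le\Lambda$, we have
\begin{equation}\label{highhigh}
\norm{Q_\pm(u_L,u_{L'})}_2^*\lesssim Z^{1/2}.
\end{equation}
For $Q_-$ and $L'\le KL$, this is part of $Y_L$. For $Q_-$ and $L'\ge2KL$, the null form is $O^*(\partial_xu_{\le2L}\,u_{L'})$, which is controlled by $Y_{2L}$. The bound for $Q_+$ then follows from \eqref{Qpm} and the Cauchy--Schwarz inequality.

For these $L$, the $L^\infty_tL^2_x$ and $L^\infty_{t,x}$ norms of $u_L$ are $O(\e)$. So \eqref{L8} and \eqref{highhigh} give $\norm{u_L}_{2k+4}^{2k+4}\lesssim\e^{2k}Z$, and therefore
\begin{equation}\label{highnorm}
\norm{g}_{2k+4}+\norm{g_x}_{2k+4}+\norm{h}_{2k+4}\lesssim(\e^{2k}Z)^{\frac1{2k+4}}.
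\end{equation}
Now $Q_\pm(\ell_x,h)=O^*(\ell_xh)$, and $\partial_xu_L$ is the convolution of $u_L$ with an integrable kernel. Combining \eqref{lowhigh}--\eqref{highnorm}, we obtain the two basic bounds
\begin{equation}\label{twobounds}
\norm{Q_\pm(v_x,h)}_2^*\lesssim Z^{1/2},\qquad\norm{hv^{k+1}}_2^*\lesssim Z^{1/2}.
\end{equation}

\textbf{The first and third terms of \eqref{defD}.} By \eqref{twobounds}, these are $O(\norm{v}_\infty^{k-2}Z)$ and $O(\norm{v}_\infty Z)$. Both are $O(\e^\gamma Z)$, since $k\ge3$.

\textbf{The second term.} Write $v_x=\ell_x+g_x$. By \eqref{lowhigh} and \eqref{twobounds}, the contribution of $\ell_x$ is $O(\norm{v}_\infty^kZ)$. For $g_x$, we give all copies of $h$ the same translation, and likewise for $v$, and factor
\[
|g_x||h|^2|v|^{2k+1}=\big(|h||v|^{k+1}\big)^{\frac{2k+1}{k+1}}\cdot|h|^{\frac1{k+1}}|g_x|.
\]
H\"older's inequality with exponents $q'$ and $q$, together with \eqref{twobounds} and \eqref{highnorm}, bounds the $L^1$ norm by a constant times
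\[
Z^{1-1/q}(\e^{2k}Z)^{1/q}=\e^{\frac k{k+1}}Z\le\e^\gamma Z.
\]

\textbf{The fourth term.} For $1\le\nu\le\Lambda$, we have
\[
G_\nu=\sum_{L\ge2K\nu}P_{\le\nu}\big(F(u_{\le L})-F(u_{\le L/2})\big).
\]
Up to conjugations, each difference is a sum of $2k+1$ products of $u_L$ with $2k$ factors equal to $u_{\le L}$ or $u_{\le L/2}$. If all these $2k$ factors are replaced by $u_{\le L/K}$, the product has frequencies at least $L/2-4kL/K\ge L/4>2\nu$, and $P_{\le\nu}$ annihilates it. So the $L$th summand is $O^*(u_L\tilde h\tilde v^{2k-1})$, with $\tilde h,\tilde v$ as in the proof of Proposition \ref{morawetz}.

By the definition of $Y_\nu$,
\[
\norm{e(u_{\le\nu})^{1/2}u_L}_2^*\lesssim L^{-(1+s_c)/2}Z^{1/2}.
\]
Applying \eqref{basic} and \eqref{twobounds} to $u^{[L]}$, scaling back, and using \eqref{slow}, we get
\[
\norm{\tilde h\tilde v^{2k-1}}_2^*\lesssim L^{1/2}\e_L^\gamma Z_{L/\Lambda_1}^{1/2}\le L^{1/2+\delta+\beta/2}\e^\gamma Z^{1/2}.
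\]
Since $\delta+\beta/2<s_c/2$, the product of these two bounds can be summed over $L$, with sum $O(\e^\gamma Z)$.
\end{proof}

Together, the last two results give the recursion on which the whole argument rests. Its proof fixes $\e_*$.

\begin{proposition}\label{recursion}
If $\e_*$ is small enough and $u$ is small above $N$, then
\[
Z_N\lesssim\e_N^2+\min\big\{\e_N^\gamma Z_{N/\Lambda_1},\ N^{2s_c}S\big\}.
\]
\end{proposition}

\begin{proof}
Rescale to $N=1$. Apply Proposition \ref{morawetz} to $u^{[L]}$, multiply by $L^{-\beta}$, and take the supremum over $L\ge1$. By \eqref{slow} and $2\delta\le\beta\le s_c$,
\[
Z_1\lesssim\e_1^2+\sup_{L\ge1}L^{-\beta}D_L+\e_*^\gamma Z_1.
\]
For $L\ge\Lambda_1$, Lemma \ref{error} gives $L^{-\beta}D_L\lesssim\e_*^\gamma L^{-\beta}Z_{L/\Lambda_1}\le\e_*^\gamma Z_1$. For $1\le L<\Lambda_1$, it gives $D_L\lesssim\min\{\e_1^\gamma Z_{1/\Lambda_1},S\}$. Since $Z_1$ is finite, the terms $O(\e_*^\gamma Z_1)$ can be absorbed.
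\end{proof}

To end the recursion we need a bound on $S$. Any polynomial dependence on the mass is acceptable here, so no cancellation is required.

\begin{lemma}\label{crude}
If $u$ is small above $1$, then
\begin{equation}\label{Lq}
\norm{u_L}_q^q\lesssim L^{-2s_c}Y_L\qquad(L\ge1),
\end{equation}
and
\[
S\lesssim\big(1+\min\{\norm{u_0}_{L^2},|J|\}\big)^{6q}(1+Z_1).
\]
\end{lemma}

\begin{proof}
Since $q\ge8$, the bound \eqref{Lq} for $L=1$ follows from \eqref{L8}, and the general case follows by scaling. Summing over $L$ gives $\norm{u_{>1}}_q^q\lesssim Z_1$. As $E(u_{\le1})\le1$, we obtain $S\lesssim|J|+Z_1$.

For the bound in terms of the mass, let $\mu=1+\norm{u_0}_{L^2}$ and $w=u_{\le K}$. The function $F(u_{\le1})$ has frequencies at most $K$, so $iw_t+w_{xx}=F(w)+G$ with
\[
G=P_{\le K}\big(F(u)-F(u_{\le1})\big)-\big(F(w)-F(u_{\le1})\big).
\]
We have $w-u_{\le1}=P_{\le K}u_{>1}$, and $G$ has bounded frequencies. Hence
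\[
\norm{G}_{q'}+\norm{G_x}_{q'}\lesssim\norm{u}_q^{q-2}\norm{u_{>1}}_q.
\]
By \eqref{massmom},
\[
\partial_t\rho(w)+\partial_xp(w)=R_1,\qquad
\partial_tp(w)+\partial_x\Big(\cT(w)+\frac{2k}{k+1}|w|^q\Big)=R_2,
\]
where $\norm{R_1}_1+\norm{R_2}_1\lesssim S^{1-1/q}Z_1^{1/q}$. Both densities have $L^\infty_tL^1_x$ norm $O(\mu^2)$. We apply Lemma \ref{interaction} and \eqref{PV}, and discard the term $\frac{2k}{k+1}|w|^{q+2}$, which is nonnegative because the equation is defocusing. This gives
\[
\norm{\partial_x|w|^2}_2^2\lesssim\mu^4+\mu^2S^{1-1/q}Z_1^{1/q}.
\]
By \eqref{L8} and $\norm{w}_\infty\lesssim1$, we conclude that
\[
S\lesssim\norm{w}_8^8+\norm{u_{>1}}_q^q\lesssim\mu^8+\mu^6S^{1-1/q}Z_1^{1/q}+Z_1.
\]
Young's inequality yields $S\lesssim\mu^{6q}(1+Z_1)$.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

\subsection{The A Priori Bound}
Both theorems follow from one scale-invariant estimate.

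\begin{proposition}\label{apriori}
There are constants $\eta>0$ and $C_0\ge1$, depending only on $k$, with the following property. Let $u$ be an $H^\infty$ solution, let $J=[0,T]$, and let $(c_N)_{N\in2^\Z}$ be positive numbers such that
\[
N^{s_c}\norm{P_Nu_0}_{L^2}\le c_N,\qquad c_N\le\max(N/L,L/N)^\delta c_L\qquad\text{for all }N,L.
\]
Suppose that for some dyadic $N_0$ and some $\Theta\ge2+\min\{N_0^{s_c}\norm{u_0}_{L^2},N_0^2T\}$,
\begin{equation}\label{hyp}
\sup_{N\ge N_0}c_N\le\eta,\qquad c_{N_0}\le\exp\big(-C_0\sqrt{\log\Theta}\big).
\end{equation}
Then
\[
\norm{u}_{L^{3k}_{t,x}(J\times\R)}^{3k}\lesssim\Theta^{6q}+\sum_{N\ge N_0}c_N^2.
\]
\end{proposition}

\begin{proof}
Rescale to $N_0=1$ and write $c=c_1$. Since $\delta<1/k-1/q$, Bernstein's inequality gives
\[
\norm{\partial_xP_{\le N}u_0}_{L^2}\lesssim N^{1-s_c}c_N,\qquad
\norm{P_{\le N}u_0}_{L^q}\lesssim N^{1/k-1/q}c_N.
\]
Thus $\cE_N(0)\le C_1c_N^2$ for all $N\ge1$, with $C_1=C_1(k)$. The function $t\mapsto\sup_{N\ge1}\cE_N(t)/c_N^2$ is continuous, because $\cE_N(t)\lesssim N^{-1-2/k}E(u_0)$ and $c_N\ge N^{-\delta}c$. We make the bootstrap assumption
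\begin{equation}\label{boot}
\cE_N(t)\le4C_1c_N^2\qquad\text{for all }N\ge1\text{ and }t\in J'=[0,T']\subset J,
\end{equation}
and we will improve $4C_1$ to $2C_1$. In Steps 1 and 2, all quantities refer to $J'$.

\textbf{Step 1}: \emph{Iteration towards low frequencies.} By \eqref{boot} and \eqref{slow}, we have $\e_N\lesssim c_N$ for $N\ge1$ and $\e_N\lesssim c/N$ for $N\le1$. Let $n$ be the largest integer with $\Lambda_1^n\le c^{-1/2}$. If $\eta$ is small, then $n-1\gtrsim\log(1/c)$ and $u$ is small above $\Lambda_1^{-n}$. For $z_j=Z_{\Lambda_1^{-j}}$, Proposition \ref{recursion} gives
\[
z_j\le C\Lambda_1^{2j}c^2+Cc^{\gamma/2}z_{j+1}\quad(1\le j<n),\qquad z_n\lesssim1+S.
\]
Take $\eta$ so small that $C\Lambda_1^2c^{\gamma/2}\le c^{\gamma/4}\le1/2$. Iterating, and then using Lemma \ref{crude} and $Z_1\lesssim z_1$, we find
\[
z_1\lesssim c^2+c^{\gamma(n-1)/4}(1+S)\lesssim c^2+e^{-\kappa\log^2(1/c)}\,\Theta^{6q}(1+z_1)
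\]
for some $\kappa=\kappa(k)>0$. By \eqref{hyp}, $\log\Theta\le C_0^{-2}\log^2(1/c)$. We choose $C_0\ge1$ with $6qC_0^{-2}\le\kappa/2$. For small $\eta$, the coefficient of $1+z_1$ is then at most $c^2$, and we conclude that
\begin{equation}\label{base}
Z_{1/\Lambda_1}\lesssim c^2,\qquad S\lesssim\Theta^{6q}.
\end{equation}

\textbf{Step 2}: \emph{Closing the bootstrap.} Let $\Gamma_N=Z_N/c_N^2$. By \eqref{base}, $\Gamma_N\lesssim1$ for $1/\Lambda_1\le N<1$. For $N\ge1$, Proposition \ref{recursion} gives
\[
\Gamma_N\le C+C\eta^\gamma\Gamma_{N/\Lambda_1}.
\]
If $\eta$ is small, induction on $N$ shows that
\begin{equation}\label{allZ}
Z_N\lesssim c_N^2\qquad\text{for all }N\ge1/\Lambda_1.
\end{equation}
By Lemma \ref{error}, $D_N\lesssim c_N^{2+\gamma}$ for $N\ge1$. Theorem \ref{increment} now gives
\[
\cE_N(t)\le C_1c_N^2+Cc_N^{2+\gamma}\le2C_1c_N^2\qquad(N\ge1,\ t\in J'),
\]
again for small $\eta$. By continuity, \eqref{boot} holds on all of $J$, and hence so do \eqref{base} and \eqref{allZ}.

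\textbf{Step 3}: \emph{The critical norm.} For $N\ge1$, \eqref{Linfty} and \eqref{boot} give $\norm{u_{\le N}}_\infty\le N^{1/k}$. By \eqref{Lq}, \eqref{allZ} and $\delta<s_c$, we also have $\norm{u_{>N}}_q^q\lesssim N^{-2s_c}c_N^2$. On the set
\[
U_N=\{(t,x)\in J\times\R:\ 2N^{1/k}<|u|\le2(2N)^{1/k}\},
\]
we have $|u|\le2|u_{>N}|$. Since $(3k-q)/k=2s_c$,
\[
\iint_{U_N}|u|^{3k}\,dx\,dt\lesssim N^{2s_c}\norm{u_{>N}}_q^q\lesssim c_N^2.
\]
The set $\{|u|\le2\}$ contributes $O(S)=O(\Theta^{6q})$. Summing over $N\ge1$ finishes the proof.
\end{proof}

\subsection{Global Well-Posedness and Scattering}
Let $0\ne u_0\in\dot H^{s_c}$, and let $u$ be the maximal solution, with lifespan $I$. The envelope $c_N=c_N(u_0)$ from \eqref{envelope} satisfies the two structural assumptions of Proposition \ref{apriori}. It does so also for each of the data
\[
u_0^n=(P_{\le2^n}-P_{\le2^{-n}})u_0\in H^\infty,
\]
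which converge to $u_0$ in $\dot H^{s_c}$ and satisfy $\norm{u_0^n}_{L^2}\le\norm{u_0}_{L^2}$. We apply the proposition to the corresponding solutions and to their time reversals, and pass to the limit using Lemma \ref{lwp}(1). It follows that
\begin{equation}\label{final}
\norm{u}_{L^{3k}_{t,x}((I\cap[-T,T])\times\R)}^{3k}\lesssim\Theta^{6q}+\norm{u_0}_{\dot H^{s_c}}^2
\end{equation}
whenever \eqref{hyp} holds with $\Theta\ge2+\min\{N_0^{s_c}\norm{u_0}_{L^2},N_0^2T\}$. Here $\norm{u_0}_{L^2}=\infty$ is allowed.

\begin{proof}[Proof of Theorem \ref{main}]
Let $R=2+\norm{u_0}_{H^s}$ and $\sigma=\min\{s-s_c,\delta\}$. By \eqref{envelope}, $c_N\lesssim_sRN^{-\sigma}$ for $N\ge1$. Choose a dyadic $N_0\sim(C_2R)^{2/\sigma}$, where $C_2=C_2(k,s)$ is large. Then
\[
\sup_{N\ge N_0}c_N\le N_0^{-\sigma/2},\qquad2+N_0^{s_c}\norm{u_0}_{L^2}\le N_0.
\]
For large $C_2$ we have $N_0^{-\sigma/2}\le\min\{\eta,\exp(-C_0\sqrt{\log N_0})\}$. So \eqref{hyp} holds with $\Theta=N_0$, for every $T$. By \eqref{final},
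\[
\norm{u}_{L^{3k}_{t,x}(I\times\R)}\le R^{C(k,s)}.
\]
Lemma \ref{lwp}(3) gives global well-posedness, the uniform $H^s$ bound, and scattering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{critical}]
Let $C_*=2C_0$ and fix $T>0$. Since $c_N\to0$ as $N\to\infty$, and since $\sqrt3<2$, condition \eqref{gap} provides arbitrarily large $N_0$ for which \eqref{hyp} holds with $\Theta=N_0^3$. We choose one with $N_0^3\ge2+N_0^2T$. Then \eqref{final} and Lemma \ref{lwp}(2) show that $(-T,T)\subset I$. As $T$ was arbitrary, $u$ is global.

If $u_0\in L^2$, we choose $N_0$ instead so that $N_0^3\ge2+N_0^{s_c}\norm{u_0}_{L^2}$. This choice does not depend on $T$. Thus $u\in L^{3k}_{t,x}(\R\times\R)$, and $u$ scatters in $H^{s_c}$ by Lemma \ref{lwp}(3).
\end{proof}

\end{document}
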